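\documentclass{article}
\usepackage{amsthm,amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Uniqueness of homogeneous solutions to the two-dimensional Navier--Stokes equations under Lyapunov conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Statistically homogeneous solutions of the Navier--Stokes equations on the whole space were constructed by Vishik and Fursikov through compactness. We prove that in the plane they are unique, and are functions of the data, for every Gaussian initial velocity of finite mean energy. Uniqueness also holds for a residual set of initial velocities of finite mean energy, and under homogeneous white-in-time forcing when the initial velocity and vorticity have an exponential moment. The proof bounds the local Lipschitz constant of the equation through the logarithm of a Lyapunov function of the vorticity.
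\end{abstract}

\section{Introduction}

Let $\nu,T>0$, let $u_0$ be a random divergence-free vector field on $\R^2$, and let $W$ be an independent Wiener process with values in the divergence-free fields of $H^1_\loc(\R^2)$. Consider
\begin{equation}\label{ns}
du+(u\cdot\nabla u+\nabla p)\,dt=\nu\Delta u\,dt+dW,\qquad \dv u=0,\qquad u(0)=u_0.
\end{equation}
We assume throughout that $u_0$ and $W$ are \emph{homogeneous}, meaning that their laws are invariant under translations of $\R^2$. This is the setting of the Kraichnan--Batchelor theory of two-dimensional turbulence~\cite{Bat,Kra}. The total energy is infinite, and the natural class of solutions is given by
\begin{equation}\label{mean}
\sup_{x\in\R^2}\E\int_0^T\!\!\int_{x+Q}\big(|u|^2+|\nabla u|^2\big)<\infty,\qquad Q=[0,1]^2.
\end{equation}
Vishik and Fursikov~\cite{VF78,VF88} obtained homogeneous solutions of the unforced equation in this class as subsequential limits in law of periodic approximations. Further constructions, including forced ones, are in~\cite{FT,Bas06,Bas08}. Compactness does not show that the limit is unique, or that the data determine the velocity. To the best of our knowledge, both questions have remained open in two dimensions, even for smooth Gaussian data.

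The deterministic theory does not answer them. Global well-posedness is known for bounded or uniformly locally square integrable velocities~\cite{GMS,BasT,Zel,Gal}. A nonzero homogeneous Gaussian field whose covariance vanishes at infinity almost surely lies in neither class. For the Euler equations, the uniqueness theorems of Cozzi and Kelliher~\cite{CK} and of Cobb and Koch~\cite{CoK} allow the velocity to grow, but require bounded vorticity. Our first result allows both to be unbounded.

\begin{theorem}\label{main}
Suppose that for some $c>0$ one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $\E\int_Q\exp(c|u_0|+c|\curl u_0|)<\infty$;
\item $W=0$ and $\E\int_Q\exp(c|u_0|^2)<\infty$.
\end{enumerate}
Then~\eqref{ns} has a weak solution $u$ with paths in $C([0,T];L^2_\loc)$ that satisfies~\eqref{mean}. It is a measurable, non-anticipating function of $(u_0,W)$, and $(u_0,W,u)$ is homogeneous. On any probability space, every weak solution with the same data that satisfies~\eqref{mean} equals $u$ almost surely. In particular, the homogeneous statistical solution is unique.
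\end{theorem}

Theorem~\ref{main} follows from Theorem~\ref{exist} and Propositions~\ref{vort1} and~\ref{vort2}. Weak solutions are specified in Definition~\ref{weak}. The competing solution need not be homogeneous or adapted, and no energy inequality is required of it. Case~(b) contains every homogeneous Gaussian velocity of finite mean energy, with no condition on regularity or on the decay of correlations.

The second result concerns approximations, such as flows in large periodic boxes.

\begin{theorem}\label{approx}
In the setting of Theorem~\ref{main}, let $v^L$, $L\in\mathbb N$, be random weak solutions with data $(v_0^L,W^L)$, not necessarily homogeneous, that satisfy~\eqref{mean} uniformly in $L$.
\begin{enumerate}[label=(\roman*)]
\item If $(v_0^L,W^L)\to(u_0,W)$ in law in $L^2_\loc\times C([0,T];H^1_\loc)$, then $v^L\to u$ in law in $L^2(0,T;L^2_\loc)$, jointly with the data.
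\item Suppose $\E\int_Q\exp(c|u_0|^2+c|\curl u_0|^2)<\infty$ for some $c>0$, and $(v_0^L,W^L)=(u_0,W)$ on $\{|x|<L\}$. Then for all $r,\epsilon>0$,
\[
L^{1-\epsilon}\esssup_{t\le T}\|v^L(t)-u(t)\|_{L^2(|x|<r)}\to0\quad\text{in probability.}
\]
\end{enumerate}
\end{theorem}

Part~(i) has a consequence for data with no tail assumption. Fix a standard probability space with a measurable, measure-preserving action of $\R^2$. Let $\mathcal H$ be the Hilbert space of divergence-free fields that are stationary under this action and satisfy $\E\int_Q|u_0|^2<\infty$.

\begin{corollary}\label{generic}
Let $W=0$. There is a residual set of $u_0\in\mathcal H$ with the following property. On any probability space, two weak solutions that satisfy~\eqref{mean} and share an initial value with the law of $u_0$ are almost surely equal.
\end{corollary}

The guiding idea comes from Chak's work on Kolmogorov equations~\cite{Chak}, which builds on~\cite{CHJ}. There, a global Lipschitz condition is replaced by local Lipschitz constants of size $o(\log V)$, where $V$ is a Lyapunov function. The exponential in Gr\"onwall's inequality is then dominated by an arbitrarily small power of $V$. In our problem, $V$ is an exponential moment of the vorticity, and homogeneity makes $\log V$ of order $\log R$ in a ball of radius $R$. We show that the one-sided Lipschitz constant of~\eqref{ns} in that ball is of order $(\log R)^\beta\log\log R$, where $\beta\le1$ depends on the tails of the data. The fluid outside the ball acts on its centre through the pressure, with strength about $R^{-1}$. For $\beta<1$ this influence is amplified only by $R^{o(1)}$, and so it disappears as $R\to\infty$.

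Theorem~\ref{main} needs the endpoint $\beta=1$. There we shrink the ball in successive time steps, as Bourgain did for the Schr\"odinger equation on the line~\cite{Bou}. The step lengths have a divergent sum, for the same reason as in Yudovich's theorem on unbounded vorticity~\cite{Yud}. The Lipschitz bound also requires control of the velocity, for which we adapt Zelik's energy estimate on large balls~\cite{Zel,Gal} to a radius that varies in space.

\subsection{Loss of uniqueness}

One normalization is unavoidable. For any smooth $h$ with $h(0)=0$, the pair $u=h(t)$, $p=-h'(t)\cdot x$ solves~\eqref{ns} with zero data. Definition~\ref{weak} therefore requires the spatial mean of $u(t)-u_0-W(t)$ to vanish. Periodic solutions have this property, and so do their limits under~\eqref{mean}, as shown in Section~\ref{sapprox}. Nothing else is assumed about the pressure.

We do not prove uniqueness for \emph{every} initial law of finite mean energy. With heavy tails, the amplification allowed by our estimates exceeds every power of $R$, and we do not know whether uniqueness can then fail. The proof also uses $\nu>0$.

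Section~\ref{sprel} collects definitions and standard tools, and Section~\ref{sdiff} proves a deterministic stability theorem. Cases~(a) and~(b) of Theorem~\ref{main} are treated in Sections~\ref{shom} and~\ref{salt}. Section~\ref{sapprox} proves Theorem~\ref{approx} and Corollary~\ref{generic}, and Section~\ref{sex} gives examples.

\section{Notation and preliminaries}\label{sprel}

By rescaling time and velocity we take $\nu=1$. Write $B(x,r)$ for open balls, $B_j=B(0,2^j)$, $u^\perp=(-u_2,u_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\omega=\curl u$. Fix $\chi\in C_c^\infty(B(0,2))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,1)$. We take $\chi$ to be the square of a smooth function, so that $|\nabla\chi|^2\le C\chi$. Fix a radial probability density $\eta\in C_c^\infty(B(0,1))$, and put $\eta_r=r^{-2}\eta(\cdot/r)$ and $f_\epsilon=f*\eta_\epsilon$. The value of $C$ may vary between occurrences. Set
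\[
\Gamma_u(t)=1+\sup_{j\ge4}j^{-3/2}4^{-j}\|u(t)\|_{H^1(B_j)}^2,\qquad
[f]_\beta=\sup_{j\ge4}j^{-\beta}\|f\|_{L^j(B_j)}.
\]
H\"older's inequality on unit balls gives
\begin{equation}\label{uloc}
\|f\|_{L^q(B(x,r))}\le Cr^{2/q}[f]_1\log(2+|x|+r),\qquad r\ge1,\ 1\le q\le4.
\end{equation}

\begin{definition}\label{weak}
\emph{Data} are divergence-free $u_0\in L^2_\loc$ and $W\in C([0,T];H^1_\loc)$ with $W(0)=0$ and $\|u_0\|^2_{L^2(B_j)}+\sup_t\|W(t)\|^2_{L^2(B_j)}=O(j^{3/2}4^j)$. A \emph{weak solution} is a divergence-free $u\in L^2(0,T;H^1_\loc)$ with $\Gamma_u\in L^1(0,T)$ such that, for almost every $t$,
\begin{equation}\label{weakform}
\langle u(t)-u_0-W(t),\varphi\rangle=\int_0^t\langle u\otimes u-\nabla u,\nabla\varphi\rangle\,ds
\end{equation}
for all divergence-free $\varphi\in C_c^\infty$, and
\begin{equation}\label{mom}
\lim_{j\to\infty}\langle u(t)-u_0-W(t),\eta_{2^j}\rangle=0.
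\end{equation}
\end{definition}

The growth conditions here are automatic in the random setting. Since $\sum j^{-3/2}<\infty$, condition~\eqref{mean} bounds $\E\|\Gamma_u\|_{L^1}$. The same argument, with Doob's inequality, applies to homogeneous data of finite mean energy. Note also that a translate of a weak solution is a weak solution with translated data.

\begin{definition}
Let $\beta\in[3/4,1]$. A weak solution $u$ is \emph{$\beta$-regular} if
\[
g_u(t):=1+[\omega(t)]_\beta+\sup_{j\ge4}j^{-4}\|u(t)\|_{L^\infty(B_j)}
\]
belongs to $L^{4/3}(0,T)$. We write $h(j)=j^\beta\log j$.
\end{definition}

Every $\beta$-regular solution is $1$-regular. We next recall the classical finite-energy theory, obtained by applying the energy method to $u-W$; see~\cite{Tem,BT}.

\begin{prop}\label{classical}
For divergence-free $u_0\in L^2(\R^2)$ and $W\in C([0,T];H^1(\R^2))$ with $W(0)=0$, equation~\eqref{ns} has a unique solution in $C([0,T];L^2)\cap L^2(0,T;H^1)$. It depends continuously on the data, $\partial_t(u-W)\in L^2(0,T;H^{-1})$, and $p=(-\Delta)^{-1}\dv\dv(u\otimes u)$. It is continuous with values in every $H^k$ if the data are. If $W=0$, it is smooth for $t>0$.
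\end{prop}

Such a solution is a weak solution in the sense of Definition~\ref{weak}. We use Ladyzhenskaya's inequality in the form
\begin{equation}\label{lad}
\|f\|_{L^4(B)}^2\le C\|f\|_{L^2(B)}\|f\|_{H^1(B)},
\end{equation}
where $B$ is a unit square or a ball of radius at least one.

The pressure is localized in the usual way~\cite{LR}. Let $F\in L^2_\loc$ be a tensor field with $\int|F|(1+|x|)^{-3}<\infty$. The operator $(-\Delta)^{-1}\dv\dv$ is bounded on $L^2$, and the gradient of its kernel is $O(|x|^{-3})$. Hence $(-\Delta)^{-1}\dv\dv(F1_{B_n})$ converges in $L^2_\loc$, modulo constants, to a limit $p[F]$, and
\begin{align}
\inf_{c\in\R}\|p[F]-c\|_{L^2(B(x,r))}&\le C\|F\|_{L^2(B(x,2r))}+Cr^2\int_{|y-x|>2r}\frac{|F(y)|}{|y-x|^3}\,dy,\label{P1}\\
|\langle\dv F+\nabla p[F],\partial^\alpha\eta_r\rangle|&\le C_\alpha r^{-|\alpha|}\int\frac{|F(y)|}{(r+|y|)^3}\,dy.\label{P2}
\end{align}

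We also localize the Biot--Savart law. Let $K(x)=x^\perp/(2\pi|x|^2)$ and $K^s=K-K*\eta_s$. By Newton's theorem $K^s$ is supported in $B(0,s)$, and $|K^s|\le C|x|^{-1}$, $|\nabla K^s|\le C|x|^{-2}$. Every divergence-free $u$ satisfies $u=\eta_s*u+K^s*\omega$. By H\"older's inequality,
\begin{equation}\label{BS1}
|u(x)|\le Cs^{-1}\|u\|_{L^2(B(x,s))}+Cs^{1/2}\|\omega\|_{L^4(B(x,s))}.
\end{equation}
Now differentiate the same identity and split $\omega$ at the boundary of $B(x,2)$. The Calder\'on--Zygmund constant on $L^q$ is $O(q)$ for $q\ge2$, so for $s\ge4$,
\begin{equation}\label{BS2}
\begin{split}
\|\nabla u\|_{L^q(B(x,1))}&\le Cq\|\omega\|_{L^q(B(x,2))}+C\log s\sup_{y\in B(x,2s)}\|\omega\|_{L^1(B(y,1))}\\
&\quad+Cs^{-1}\|u\|_{L^\infty(B(x,2s))}.
\end{split}
\end{equation}

\begin{lemma}\label{pressure}
Every weak solution satisfies, for almost every $t$,
\begin{gather}
u(t)=u_0+W(t)+\int_0^t\big(\Delta u-\dv(u\otimes u)-\nabla p[u\otimes u]\big)\,ds,\label{full}\\
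|\langle u(t)-u_0-W(t),\eta_{2^j}\rangle|\le Cj^{3/2}2^{-j}\|\Gamma_u\|_{L^1},\qquad j\ge4.\label{momq}
\end{gather}
\end{lemma}
\begin{proof}
Let $H$ be the difference of the two sides of~\eqref{full} at time $t$. It is divergence-free by the definition of $p[\cdot]$, and curl-free by~\eqref{weakform}. It is therefore harmonic, and $|\partial^\alpha H(0)|=|\langle H,\partial^\alpha\eta_{2^j}\rangle|$ for all $j$. By~\eqref{P2}, the time integral contributes at most $C_\alpha j^{3/2}2^{-j}\|\Gamma_u\|_{L^1}$ to this pairing. The contribution of $u(t)-u_0-W(t)$ also tends to zero, by~\eqref{mom} if $\alpha=0$ and by the growth conditions otherwise. Thus $H=0$, and~\eqref{momq} is the bound just used.
\end{proof}

\section{Estimates on differences of solutions}\label{sdiff}

This section is deterministic, and its constants are absolute. We begin with the local one-sided Lipschitz bound.

\begin{lemma}\label{form}
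Let $u$ be $\beta$-regular, $j\ge4$ and $0<\epsilon\le1$. For almost every $t$ and every $f\in H^1$ supported in $B_{j+1}$,
\[
\int|\nabla u_\epsilon(t)|\,|f|^2\le\|\nabla f\|_2^2+Cg_u(t)^{4/3}h(j)\|f\|_2^2.
\]
\end{lemma}
\begin{proof}
Apply~\eqref{BS2} with $q=4+\log j$, $s=j^4$ and $x\in B_{j+2}$. All balls involved lie in $B_{j+j_0}$ for an absolute $j_0\ge4$. Since $q\le j+j_0$, we get $\|\nabla u_\epsilon\|_{L^q(S)}\le\Theta:=Cg_uh(j)$ on every unit square $S$ that meets $B_{j+1}$. Let $q'=q/(q-1)$. H\"older's inequality, interpolation of $L^{2q'}$ between $L^2$ and $L^4$, \eqref{lad} and Young's inequality give
\[
\int_S|\nabla u_\epsilon||f|^2\le C\Theta\|f\|_{L^2(S)}^{2/q'}\|f\|_{H^1(S)}^{2/q}\le\|f\|_{H^1(S)}^2+(C\Theta)^{q'}\|f\|_{L^2(S)}^2.
\]
Here $q'\le4/3$ and $h(j)^{q'-1}\le e^2$. Sum over a tiling by unit squares.
\end{proof}

Let $u$ be a $\beta$-regular weak solution and let $v$ be any weak solution. Put $w=v-u$, $\chi_j=\chi(2^{-j}\cdot)$ and
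\[
g=\Gamma_u+\Gamma_v+g_u^{4/3},\qquad y_j=2^{-j}\|\chi_jw\|_2,\qquad Y_m=\sum_{j=4}^m2^{-j}y_j.
\]
We use the representatives given by~\eqref{full}, which are continuous in time as distributions. Note that $\|w\|_{L^2(B_j)}\le4^jY_m$ for $4\le j\le m$.

\begin{lemma}\label{gron}
There is $C_0$ such that, if $m\ge4$ and the data of $u$ and $v$ agree on $B_{m+3}$, then $Y_m(0)=0$ and
\begin{equation}\label{groneq}
Y_m(t)\le\big(Y_m(s)+m2^{-m}\big)\exp\Big(C_0h(m)\int_s^tg\Big),\qquad0\le s\le t\le T.
\end{equation}
\end{lemma}
\begin{proof}
Let $F=v\otimes v-u\otimes u$ and $\pi=p[F]$. By Lemma~\ref{pressure}, on $B_{m+2}$ we have $w_\epsilon(0)=0$ and
\[
\partial_tw_\epsilon=\Delta w_\epsilon-v_\epsilon\cdot\nabla w_\epsilon-w_\epsilon\cdot\nabla u_\epsilon-\nabla\pi_\epsilon+R_\epsilon.
\]
The commutator $R_\epsilon$ tends to zero in $L^1(0,T;L^2_\loc)$, by Lemma~\ref{comm} and dominated convergence. For $4\le j\le m+1$, $f=\chi_jw_\epsilon$ and any $c=c(t)$,
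\begin{align*}
\tfrac12\tfrac{d}{dt}\|f\|_2^2+\|\nabla f\|_2^2&=\int|\nabla\chi_j|^2|w_\epsilon|^2+\int\big(|w_\epsilon|^2v_\epsilon+2(\pi_\epsilon-c)w_\epsilon\big)\cdot\chi_j\nabla\chi_j\\
&\quad-\int f\cdot(f\cdot\nabla u_\epsilon)+\int\chi_jf\cdot R_\epsilon.
\end{align*}
Take $c$ to be the mean of $\pi$ on $B_{j+1}$. Use Lemma~\ref{form} and $|\nabla\chi_j|^2\le C4^{-j}\chi_j$. Every remaining term then contains a factor $\|f\|_2$, so
\[
\tfrac{d}{dt}\|f\|_2\le Cg\,h(j)\|f\|_2+C4^{-j}\|w_\epsilon\|+C2^{-j}\big(\||w_\epsilon||v_\epsilon|\|+\|\pi_\epsilon-c\|\big)+\|R_\epsilon\|,
\]
where the unlabelled norms are those of $L^2(B_{j+1})$. These norms converge in $L^1(0,T)$ as $\epsilon\to0$, by~\eqref{lad} and~\eqref{P1}. Gr\"onwall's inequality with $j=m+1$ shows that $w(t)$ is bounded in $L^2(B_{m+1})$, uniformly in $t$. For $j\le m$ we may therefore integrate from $s$ to $t$ and let $\epsilon\to0$.

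To estimate the limiting terms, put $\Phi=|w|(1+|u|+|w|)$. Up to a constant, $\Phi$ dominates $|w|$, $|w||v|$ and $|F|$. We claim that
\begin{equation}\label{bl}
4^{-l}\big(\|\Phi\|_{L^2(B_l)}+\|\Phi\|_{L^1(B_l)}\big)\le Cg\,b_l,\qquad
b_l=\begin{cases}l^{3/4}y_l,&4\le l\le m,\\ l^{3/2},&l>m.\end{cases}
\end{equation}
Indeed, the $H^1(B_l)$ norms of $u$ and $w$ are at most $C2^ll^{3/4}g^{1/2}$. With~\eqref{lad}, this proves the case $l>m$. For $l\le m$, use $\|w\|_{L^2(B_l)}\le2^ly_l$. The $L^1$ bound then follows from the Cauchy--Schwarz inequality, and the $L^2$ bound follows from
\[
\|\Phi\|_{L^2(B_l)}\le C\|w\|_{L^2(B_l)}\big(l^4g_u+\|w\|_{H^1(B_l)}\big).
\]

Combining~\eqref{bl} with~\eqref{P1}, we obtain
\[
y_j(t)\le y_j(s)+C\int_s^tg\Big(h(j)y_j+b_{j+2}+\sum_{l>j}2^{-l}b_l\Big),\qquad4\le j\le m.
\]
Multiply by $2^{-j}$ and sum over $j$. Since $m^{3/4}\le h(m)$,
\[
Y_m(t)\le Y_m(s)+C_0h(m)\int_s^tg\,\big(Y_m+m2^{-m}\big).
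\]
Gr\"onwall's inequality gives~\eqref{groneq}.
\end{proof}

\begin{theorem}\label{stab}
For all $A,r,\delta>0$ there is $L>0$ with the following property. If $u$ is $1$-regular, $\|g\|_{L^1}\le A$, and the data of $u$ and $v$ agree on $B(0,L)$, then
\[
\sup_{t\le T}\|u(t)-v(t)\|_{L^2(B(0,r))}\le\delta.
\]
In particular, a $1$-regular weak solution is the only weak solution with its data.
\end{theorem}
\begin{proof}
Let $m=2^i\ge16$, and let the data agree on $B_{m+3}$. Suppose that $Y_m(s)\le2^{-m/2}$ and $C_0\int_s^tg\le(8\log m)^{-1}$. Then~\eqref{groneq} gives
\begin{equation}\label{step}
Y_{m/2}(t)\le Y_m(t)\le2^{1-m/2}e^{m/8}\le2^{-m/4}.
\end{equation}
Choose $j\ge4$ with $2^j\ge r$, and then $k\ge4$ with $2^k\ge j$ and $4^j2^{-2^{k-1}}\le\delta$. As the harmonic series diverges, there is $n$ with
\[
\sum_{i=k+1}^n(8i\log2)^{-1}\ge C_0A.
\]
Let $L=2^{2^n+3}$. Split $[0,T]$ into consecutive, possibly degenerate, intervals $I_n,\dots,I_{k+1}$ with $C_0\int_{I_i}g\le(8i\log2)^{-1}$. Start from $Y_{2^n}(0)=0$ and apply~\eqref{step} with $m=2^i$ on $I_i$. Each step supplies the hypothesis of the next. Hence $Y_{2^k}\le2^{-2^{k-1}}$ on all of $[0,T]$, which proves the claim.
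\end{proof}

\section{Homogeneous solutions}\label{shom}

By Theorem~\ref{stab}, it remains to construct one regular solution. From now on, constants may depend on $T$.

\subsection{Growth of the velocity}

\begin{prop}\label{velocity}
Let $u$ be as in Proposition~\ref{classical}, and let $\gamma(t)=1+[\omega(t)]_1$. Suppose that
\[
[u_0]_1+\sup_{t\le T}\big([W(t)]_1+[\curl W(t)]_1\big)+\|\gamma\|_{L^1}\le A.
\]
Then $|u(t,x)|\le C_A\gamma(t)\log^4(2+|x|)$, where $C_A$ depends only on $A$ and $T$.
\end{prop}
\begin{proof}
Put $\Lambda(x)=\log(M+|x|)$ and $\rho=\Lambda^5$, where $M\ge e$ is so large that $|\nabla\rho|\le1$ and $\rho\le M+|x|$. Until the last step, constants depend on $A$ but not on $M$. Let $v=u-W$ and
\[
N(t)=1+\sup_x\frac{\|v(t)\|_{L^2(B(x,\rho(x)))}}{\rho(x)\Lambda(x)^2}.
\]
This function is finite and continuous, because $v\in C([0,T];L^2)$.

Fix $x$ and write $\rho=\rho(x)$, $\Lambda=\Lambda(x)$. Let $r=2^l\rho$ with $l\ge0$. For $y\in B(x,r)$ we have $\rho(y)\le2r$ and $\Lambda(y)\le C(1+l)\Lambda$. By Vitali's lemma, $B(x,r)$ is covered by balls $B(y_i,\rho(y_i))$ with $y_i\in B(x,r)$ and $\sum\rho(y_i)^2\le Cr^2$. Together with~\eqref{uloc} for $W$, this gives
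\begin{equation}\label{cover}
\|v\|_{L^2(B(x,r))}+\|u\|_{L^2(B(x,r))}\le Cr(1+l)^2N\Lambda^2.
\end{equation}
Apply~\eqref{BS1} with $s=\Lambda^3$, and use~\eqref{cover} and~\eqref{uloc}. We obtain
\begin{equation}\label{supu}
\|u\|_{L^\infty(B(x,4\rho))}\le Cs^{-1}\rho N\Lambda^2+Cs\gamma\Lambda\le C(N+\gamma)\Lambda^4.
\end{equation}
Hence~\eqref{P1} and~\eqref{cover} yield, for a suitable $c=c(t)$,
\begin{equation}\label{bern}
\big\|p-c+\tfrac12|u|^2\big\|_{L^2(B(x,2\rho))}\le C\rho(N+\gamma)N\Lambda^6.
\end{equation}

The equation for $v$ reads $\partial_tv+\omega u^\perp+\nabla(p+\frac12|u|^2)=\nabla^\perp\omega$. Test it with $\phi^2v$, where $\phi=\chi((\cdot-x)/\rho)$. Since $v\cdot u^\perp=v\cdot W^\perp$,
\begin{align*}
\tfrac12\tfrac d{dt}\|\phi v\|_2^2&=-\int\phi^2\omega\,v\cdot W^\perp+\int\big(p-c+\tfrac12|u|^2\big)v\cdot\nabla\phi^2\\
&\quad-\int\phi^2\omega(\omega-\curl W)-\int\omega\,v\cdot\nabla^\perp\phi^2.
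\end{align*}
Use~\eqref{uloc}, \eqref{cover}, \eqref{bern} and $-\omega(\omega-\curl W)\le|\curl W|^2$. The four terms are bounded above by $C\rho^2$ times
\[
\gamma N\Lambda^4,\qquad(N+\gamma)N^2\Lambda^3,\qquad\Lambda^2,\qquad\gamma N,
\]
respectively. Integrate in time, divide by $\rho^2\Lambda^4$ and take the supremum over $x$. This gives
\[
N(t)^2\le C_1+C_1\int_0^t\Big(\gamma+\frac{N}{\log M}\Big)N^2.
\]
As long as $N\le\log M$, Gr\"onwall's inequality gives $N^2\le C_1e^{2C_1A}$. Choose $M$ with $(\log M)^2>C_1e^{2C_1A}$. By continuity the bound then holds on $[0,T]$, and~\eqref{supu} completes the proof.
\end{proof}

\subsection{Moment estimates for truncated data}

For a random field $f$, write $\|f\|_{(q)}=\esssup_x(\E|f(x)|^q)^{1/q}$. Both cases of Theorem~\ref{main} imply
\begin{equation}\label{u0mom}
\|u_0\|_{(q)}\le Cq,\qquad q\ge2,
\end{equation}
and we assume this for the rest of the section. Constants may now depend on the law of the data, but not on $q$ or on the truncation scale $L\in\mathbb N$.

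\begin{lemma}\label{union}
If $\|f\|_{(q)}\le aq^\beta$ for all $q\ge4$, then $\E[f]_\beta^2\le Ca^2$.
\end{lemma}
\begin{proof}
We have $\E\|f\|_{L^j(B_j)}^j\le(8aj^\beta)^j$. For $\lambda\ge2$, the probability that $[f]_\beta>8a\lambda$ is therefore at most $\sum_{j\ge4}\lambda^{-j}\le2\lambda^{-4}$.
\end{proof}

Given a divergence-free $f$ and $z\in\R^2$, write $f=\nabla^\perp\psi$, where $\psi$ has mean zero on $B(z,2L)$. Define
\[
\mathcal T_{L,z}f=\nabla^\perp\big(\chi((\cdot-z)/L)\,\psi\big).
\]
This field is divergence-free, equals $f$ on $B(z,L)$ and is supported in $B(z,2L)$. On the latter ball, $|\psi(x)|\le C\int_{B(z,2L)}|f(y)||x-y|^{-1}dy$. Minkowski's inequality therefore gives
\begin{equation}\label{trunc}
\|\mathcal T_{L,z}f\|_{(q)}\le C\|f\|_{(q)},\qquad\|\curl\mathcal T_{L,z}f\|_{(q)}\le\|\curl f\|_{(q)}+C\|f\|_{(q)}.
\end{equation}

Let $\xi$ be uniform on $B(0,1/2)$ and independent of the data. Let $\bar u^L$ and $u^L$ be the finite-energy solutions whose data are obtained from $(u_0,W)$ by $\mathcal T_{L,0}$ and $\mathcal T_{L,L\xi}$, respectively. Denote their vorticities by $\bar\omega^L$ and $\omega^L$. The data of $u^L$ agree with $(u_0,W)$ on $B(0,L/2)$.

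The random centre turns integral bounds into pointwise ones. By homogeneity, the law of $u^L$ given $\xi$ is that of $\bar u^L(\cdot,\cdot-L\xi)$. So for every measurable $\Psi\ge0$ and almost every $x$,
\begin{equation}\label{avg}
\E\,\Psi\big(u^L(t,x),\nabla u^L(t,x)\big)\le\frac{4}{\pi L^2}\,\E\int_{\R^2}\Psi\big(\bar u^L(t),\nabla\bar u^L(t)\big).
\end{equation}
It\^o's formula and~\eqref{trunc} give $\E\|\bar u^L(t)\|_2^2+2\E\int_0^t\|\nabla\bar u^L\|_2^2\le CL^2$. By~\eqref{avg}, the fields $u^L$ satisfy~\eqref{mean} uniformly in $L$.

\begin{assumption}\label{A1}
There is $\beta\in[3/4,1]$ such that $\|u_0\|_{(q)}+\|\curl u_0\|_{(q)}\le Cq^\beta$ for all $q\ge2$.
\end{assumption}

Case~(a) of Theorem~\ref{main} is Assumption~\ref{A1} with $\beta=1$.

\begin{prop}\label{vort1}
Under Assumption~\ref{A1}, $\|\omega^L(t)\|_{(q)}\le Cq^\beta$ for all $t\le T$ and $q\ge2$.
\end{prop}
\begin{proof}
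It suffices to take $q\ge4$ even. Let $\sigma(x)^2=\E|\curl\mathcal T_{L,0}W(1,x)|^2$. By~\eqref{trunc}, $\|\sigma\|_q\le CL^{2/q}$. Suppose first that the truncated data are smooth, and apply It\^o's formula to the Lyapunov function $\int(\bar\omega^L)^q$. The transport term integrates to zero and the viscous term is nonpositive. By H\"older's inequality, the It\^o correction is at most
\[
\tfrac12q^2\|\sigma\|_q^2\Big(\int(\bar\omega^L)^q\Big)^{1-2/q}.
\]
Localize the martingale, take expectations, and use Jensen's inequality and comparison with the corresponding ordinary differential equation. For $m(t)=\E\int(\bar\omega^L(t))^q$ this yields
\[
m(t)^{2/q}\le m(0)^{2/q}+qt\|\sigma\|_q^2\le CL^{4/q}q^{2\beta}.
\]
Mollifying the truncated data increases neither $m(0)$ nor $\|\sigma\|_q$. The bound therefore holds in general, by continuous dependence and Fatou's lemma. Now apply~\eqref{avg}.
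\end{proof}

\subsection{Existence and uniqueness}

\begin{theorem}\label{exist}
Assume~\eqref{u0mom}, and suppose that for some $\beta\in[3/4,1]$,
\begin{equation}\label{V}
\|\omega^L(t)\|_{(q)}\le Ct^{-1/2}q^\beta,\qquad0<t\le T,\quad q\ge2,\quad L\in\mathbb N.
\end{equation}
Then there are a Borel set $\mathcal D$ of data, of full measure for the law of $(u_0,W)$, and a Borel non-anticipating map $S:\mathcal D\to C([0,T];L^2_\loc)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For all data in $\mathcal D$, the value of $S$ is a $\beta$-regular weak solution, and there is no other weak solution.
\item The field $u=S(u_0,W)$ satisfies~\eqref{mean}, and $(u_0,W,u)$ is homogeneous.
\end{enumerate}
\end{theorem}
\begin{proof}
Lemma~\ref{union} and~\eqref{V} give $\E\int_0^T[\omega^L(t)]_\beta^{4/3}dt\le C$. By~\eqref{trunc} and the same lemma, the norms of the truncated data that appear in Proposition~\ref{velocity} are bounded in probability. For the supremum in time of the Gaussian terms, one inserts Doob's inequality in the proof of the lemma. Proposition~\ref{velocity} and the uniform bound~\eqref{mean} now show that
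\[
A_L=\|\Gamma_{u^L}\|_{L^1}+\|g_{u^L}^{4/3}\|_{L^1}
\]
is bounded in probability.

For $L\le L'$, the data of $u^L$ and $u^{L'}$ agree on $B(0,L/2)$. By Theorem~\ref{stab}, the sequence $(u^L)$ is Cauchy in probability in $C([0,T];L^2_\loc)$. Choose a subsequence $u^{L_n}$ that converges almost surely, and call its limit $u$. Then $u$ satisfies~\eqref{weakform}, and it satisfies~\eqref{mean} by Fatou's lemma. Moreover $\liminf_nA_{L_n}<\infty$ almost surely. Thus~\eqref{momq} passes to the limit with a finite constant and gives~\eqref{mom}. The quantities $\Gamma_u(t)$ and $g_u(t)$ are lower semicontinuous under convergence in $L^2_\loc$, so $u$ is a $\beta$-regular weak solution. By Theorem~\ref{stab} it is the only weak solution with its data. In particular it does not depend on $\xi$.

By Fubini's theorem, fix a value of $\xi$ for which, almost surely, $u^{L_n}$ converges and $\liminf_nA_{L_n}<\infty$. Let $\mathcal D$ be the set of data with these two properties, and let $S$ be the limit. It is a pointwise limit of continuous non-anticipating maps, and the preceding argument proves~(i). Finally, for each fixed translation the translated data lie in $\mathcal D$ almost surely. By uniqueness, $S$ commutes almost surely with that translation, which gives homogeneity.
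\end{proof}

Together with Proposition~\ref{vort1}, this proves case~(a) of Theorem~\ref{main}.

\section{Alternative assumptions for the unforced equation}\label{salt}

When $W=0$, no assumption on the initial vorticity is needed. Case~(b) of Theorem~\ref{main} can be restated as follows.

\begin{assumption}\label{A2}
We have $W=0$ and $\|u_0\|_{(q)}\le C\sqrt q$ for all $q\ge2$.
\end{assumption}

The next lemma is a local smoothing estimate in the spirit of Jia and \v Sver\'ak~\cite{JS}. Its first step, an energy bound on concentric balls, is of the type used in~\cite{BasT,BKT}.

\begin{lemma}\label{smooth}
There are absolute constants $c_0,C_2>0$ with the following property. Let $u$ be a finite-energy solution with $W=0$, and let
\[
\mathcal M(x)=\sup_{r>0}r^{-2}\int_{B(x,r)}|u(0)|^2.
\]
If $\mathcal M(x)\le\mu$ and $0<t\le c_0/\mu$, then $|\omega(t,x)|\le C_2(\mu/t)^{1/2}$.
\end{lemma}
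\begin{proof}
Replacing $u$ by $\sqrt t\,u(t\,\cdot,x+\sqrt t\,\cdot)$, we may assume that $x=0$, $t=1$ and $\mu\le c_0$. The function
\[
e(s)=\sup_{r\ge1}r^{-2}\Big(\sup_{s'\le s}\int_{B(0,r)}|u(s')|^2+\int_0^s\!\!\int_{B(0,r)}|\nabla u|^2\Big)
\]
is finite, continuous and nondecreasing, and $e(0)\le\mu$. For $\phi=\chi(\cdot/r)$, the local energy equality reads
\[
\|\phi u(s)\|_2^2+2\int_0^s\|\phi\nabla u\|_2^2=\|\phi u(0)\|_2^2+\int_0^s\!\!\int\Big(|u|^2\Delta\phi^2+\big(|u|^2+2(p-c)\big)u\cdot\nabla\phi^2\Big).
\]
Let $s\le1$ and $r\ge1$. By~\eqref{lad} and~\eqref{P1}, both $|u|^2$ and $p-c$, for a suitable $c=c(t)$, have norm at most $Cr^2e(s)$ in $L^1(0,s;L^2(B(0,2r)))$. Also $\|u\cdot\nabla\phi^2\|_2\le Ce(s)^{1/2}$ on $[0,s]$. Therefore
\[
e(s)\le C\mu+C\int_0^se+Ce(s)^{3/2}.
\]
Gr\"onwall's inequality gives $e(s)\le C(\mu+e(s)^{3/2})$. If $c_0$ is small, continuity gives $e(1)\le C\mu$. On $(0,1)\times B(0,1)$ we then have $\|\omega\|_{L^2}\le C\sqrt\mu$, and $\|u\|_{L^4}\le C$ by~\eqref{lad}. The claim follows from Lemma~\ref{moser}.
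\end{proof}

Lemma~\ref{smooth} covers only a short time, which depends on the level $\mu$. This is enough, because each level of the vorticity has its own Lyapunov function.

\begin{prop}\label{vort2}
Under Assumption~\ref{A2}, the bound~\eqref{V} holds with $\beta=1$.
\end{prop}
\begin{proof}
Let $0<t\le T$, $\mu\ge1$ and $s=\min(t,c_0/\mu)$. Then $t/s\le C\mu$. Hence there is $a=a(T)$ such that
\[
C_2(\mu/s)^{1/2}\le\lambda:=a\mu/\sqrt t.
\]
Lemma~\ref{smooth}, applied to $\bar u^L$, shows that $\{|\bar\omega^L(s)|>\lambda\}\subset\{\mathcal M>\mu\}$.

The vorticity solves an advection--diffusion equation with divergence-free drift. So $\int(|\bar\omega^L|-\lambda)_+$ and $\|\bar\omega^L\|_2$ are nonincreasing in time. The latter fact and the energy equality give $2s\|\bar\omega^L(s)\|_2^2\le\|\bar u^L(0)\|_2^2$. By the Cauchy--Schwarz inequality,
\[
\int\big(\sqrt t\,|\bar\omega^L(t)|-a\mu\big)_+\le\sqrt t\int\big(|\bar\omega^L(s)|-\lambda\big)_+\le C\sqrt\mu\,\|\bar u^L(0)\|_2\,|\{\mathcal M>\mu\}|^{1/2}.
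\]
The weak-type maximal inequality, Assumption~\ref{A2} and~\eqref{trunc} give
\[
\E|\{\mathcal M>\mu\}|\le C\,\E\int|\bar u^L(0)|^21_{\{2\pi|\bar u^L(0)|^2>\mu\}}\le CL^2e^{-c\mu}.
\]
Since $\E\|\bar u^L(0)\|_2^2\le CL^2$, we conclude from~\eqref{avg} that
\[
\E\big(\sqrt t\,|\omega^L(t,x)|-a\mu\big)_+\le C\sqrt\mu\,e^{-c\mu/2},\qquad\mu\ge1.
\]
Thus $\sqrt t\,\omega^L(t,x)$ has exponential tails, uniformly in $t$, $x$ and $L$. This is~\eqref{V}.
\end{proof}

Together with Theorem~\ref{exist}, this proves case~(b) of Theorem~\ref{main}.

\section{Convergence of approximations}\label{sapprox}

\begin{proof}[Proof of Theorem~\ref{approx}]
(i) For each $j$, the fields $v^L-W^L$ are bounded in probability in $L^2(0,T;H^1(B_j))$. By~\eqref{full}, \eqref{lad} and~\eqref{P1}, their time derivatives are bounded in probability in $L^1(0,T;H^{-1}(B_j))$. A set of functions bounded in both senses is relatively compact in $L^2((0,T)\times B_j)$, by~\cite[Corollary~4]{Sim}. Hence the laws of $(v_0^L,W^L,v^L)$ are tight.

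Let $(u_0,W,v)$ be any subsequential limit. By Skorokhod's theorem we may assume almost sure convergence. Then $v$ satisfies~\eqref{weakform}, and it satisfies~\eqref{mean} by Fatou's lemma. From~\eqref{momq} and Fatou's lemma,
\[
\E\int_0^T|\langle v(t)-u_0-W(t),\eta_{2^j}\rangle|\,dt\le Cj^{3/2}2^{-j}.
\]
The right-hand side is summable, so~\eqref{mom} holds almost surely. Theorem~\ref{exist} gives $v=S(u_0,W)$, which identifies the limit.

(ii) Assumption~\ref{A1} holds with $\beta=3/4$, so $u$ is $\frac34$-regular. Apply Lemma~\ref{gron} to $u$ and $v^L$, with $s=0$ and $m=\lfloor\log_2L\rfloor-3$. For large $L$,
\[
\esssup_{t\le T}\|v^L(t)-u(t)\|_{L^2(B(0,r))}\le C_r\frac{\log L}{L}\exp\Big(C\|g\|_{L^1}(\log L)^{3/4}\log\log L\Big).
\]
The random variable $\|g\|_{L^1}$ depends on $L$, but it is bounded in probability by~\eqref{mean}. The claim follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{generic}]
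We first check that bounded fields are dense in $\mathcal H$. By the spectral theorem, $u_0\in\mathcal H$ is a limit of fields $\bar u+u_0*\phi$, where $\bar u$ is invariant under the action and $\hat\phi\in C_c^\infty(\R^2\setminus\{0\})$. Since $\dv u_0=0$, we have $u_0*\phi=\nabla^\perp\sum_iu_{0,i}*\phi_i$ with Schwartz functions $\phi_i$. Truncating the values of $\bar u$ and of the components $u_{0,i}$ in this expression gives bounded approximations in $\mathcal H$.

Let $d$ be a bounded metric for $L^2(0,T;L^2_\loc)$. Define $D_n(u_0)$ as the supremum of $\E\,d(v,v')$ over all pairs as in the statement for which the left-hand side of~\eqref{mean} is at most $n$, with $\sup\emptyset=0$. Suppose that $u_0^k\to u_0$ in $\mathcal H$ and that $u_0$ is bounded. By Theorem~\ref{approx}(i), every corresponding sequence of triples $(u_0^k,v^k,v'^k)$ converges in law to $(u_0,S(u_0,0),S(u_0,0))$. Hence $D_n(u_0^k)\to0$.

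It follows that each set $\{D_n<1/l\}$ contains a neighbourhood of every bounded field, and so has dense interior. The intersection over $n,l\in\mathbb N$ is the required residual set.
\end{proof}

\section{Examples}\label{sex}

\subsection{Gaussian fields}

Let $u_0$ be a centred, homogeneous, divergence-free Gaussian field, and let $\mathcal E$ be the trace of its spectral measure. If $\mathcal E(\R^2)<\infty$, then $\|u_0\|_{(q)}\le C\sqrt q$. Theorem~\ref{main}(b) therefore covers freely decaying Gaussian turbulence with any integrable energy spectrum. This includes spectra with a $k^{-5/3}$ or $k^{-3}$ tail, whose mean enstrophy is infinite.

If also $\int|k|^2\,\mathcal E(dk)<\infty$, then Theorems~\ref{main}(a) and~\ref{approx}(ii) apply. They allow any homogeneous white-in-time Gaussian force with finite mean rates of energy and enstrophy injection. In particular, they cover a fluid stirred from rest.

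\subsection{Poisson distributed vortices}

Let $\psi\in C_c^\infty(\R^2)$ be nonzero, let $(x_i)$ be a Poisson process of constant intensity, and put $u_0=\sum_i\nabla^\perp\psi(\cdot-x_i)$. Then $|u_0(x)|+|\curl u_0(x)|$ is dominated by a multiple of a Poisson variable, so Theorem~\ref{main}(a) applies. The $L^q$ norms of this variable grow like $q/\log q$. This example therefore uses the endpoint $\beta=1$, although its paths are smooth.

\appendix
\section{Auxiliary results}

The first lemma is a commutator estimate in the manner of~\cite{CET}. The second is a special case of the local maximum estimate for divergence-free drifts~\cite{NU}.

\begin{lemma}\label{comm}
Let $a,b\in H^1_\loc(\R^2)$ be vector fields, $r\ge1$ and $0<\epsilon\le1$. Then
\[
\|(a\cdot\nabla b)_\epsilon-a_\epsilon\cdot\nabla b_\epsilon\|_{L^2(B(0,r))}\le C\|\nabla b\|_{L^2(B(0,r+1))}\sup_{|x|\le r}\|\nabla a\|_{L^2(B(x,\epsilon))},
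\]
and the right-hand side tends to zero with $\epsilon$.
\end{lemma}
\begin{proof}
At the point $x$, the difference equals $\int\eta_\epsilon(x-y)(a(y)-a_\epsilon(x))\cdot\nabla b(y)\,dy$. By Poincar\'e's inequality, its modulus is at most $C\epsilon^{-1}\|\nabla a\|_{L^2(B(x,\epsilon))}\|\nabla b\|_{L^2(B(x,\epsilon))}$. Square and integrate in $x$.
\end{proof}

\begin{lemma}\label{moser}
Let $P_r=(1-r^2,1]\times B(0,r)$. Let $u$ and $\omega$ be smooth on $P_1$, with $\dv u=0$, $\partial_t\omega+u\cdot\nabla\omega=\Delta\omega$ and $\|u\|_{L^4(P_1)}\le A$. Then $|\omega(1,0)|\le C_A\|\omega\|_{L^2(P_1)}$.
\end{lemma}
\begin{proof}
For $a\ge1$, the function $f=|\omega|^a$ is a subsolution. Let $\frac12\le r<r'\le\frac34$, and let $\zeta$ be a cutoff that equals one on $P_r$ and vanishes on the parabolic boundary of $P_{r'}$. Testing with $\zeta^2f$ gives
\[
\sup_t\|\zeta f\|_2^2+\int\|\nabla(\zeta f)\|_2^2\,dt\le\frac{C}{(r'-r)^2}\int_{P_{r'}}(1+|u|)f^2.
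\]
By~\eqref{lad} and H\"older's inequality, $\|f\|_{L^4(P_r)}\le C_A(r'-r)^{-1}\|f\|_{L^{8/3}(P_{r'})}$. Moser's iteration with $a=(3/2)^n$, followed by interpolation and Young's inequality, yields
\[
\|\omega\|_{L^\infty(P_r)}\le\frac{C_A\|\omega\|_{L^{8/3}(P_{r'})}}{(r'-r)^3}\le\frac1{32}\|\omega\|_{L^\infty(P_{r'})}+\frac{C_A\|\omega\|_{L^2(P_1)}}{(r'-r)^4}.
\]
Iterate the last inequality along the radii $\frac34-2^{-n}$, $n\ge2$. Since $\omega$ is bounded on $P_{3/4}$, the claim follows.
\end{proof}

\end{document}
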